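# Asymptotic normality of integrated optimal transport quantiles

Claude

*Autonomous unpublished manuscript*

**Abstract.** The optimal transport map from a reference density to an empirical measure is a multivariate version of the sample quantile function. In dimension four and higher, the remainder in its usual linearization is too large to yield a central limit theorem. We show that integrals of this map, and of its potential, against compactly supported test functions are nevertheless asymptotically normal about their means, at rate $\sqrt n$ and in every dimension. The reference density is log-concave on a bounded convex set. The sampled distribution is arbitrary, apart from having a finite moment of some positive order. It need not have a density, and its transport map may be discontinuous. We also obtain a consistent variance estimator, a two-sample test and weak convergence of the quantile process in a negative Sobolev space. For compactly supported distributions with a locally Hölder map, the result extends to the transport plan. The examples are the optimal matching problem and a distribution on a sphere.

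## 1. Introduction

Let $\rho$ be a probability density on a bounded, open, convex set $\mathcal X\subset\mathbb R^d$. The *transport quantile function* of a distribution $P$ on $\mathbb R^d$ is the almost everywhere unique gradient $T_P=\nabla\varphi_P$ of a convex function such that

$$\int_{\mathcal X}v(T_P(x))\rho(x)\,dx=\int v\,dP\tag{1.1}$$

for all bounded continuous $v$; see [3, 19]. If $P$ has a second moment, then $T_P$ is the optimal transport map for the quadratic cost.

Given a random sample from $P$ with empirical measure $P_n$, the natural estimator is $T_n:=T_{P_n}$. It involves no tuning parameter and underlies multivariate notions of rank, depth and $L$-moment [3, 4, 11]. For $d=1$ and $\rho$ uniform on $(0,1)$, it is the sample quantile function. Its integrals are then $L$-statistics, which for smooth trimmed weights are asymptotically normal under almost no assumptions on $P$ [25]. The problem considered here is to find the corresponding theorem in dimension $d$.

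The difficulty is already visible for $P=\rho$. A Taylor expansion in (1.1) gives

$$\int\nabla v(x)\cdot\{T_n(x)-x\}\rho(x)\,dx=\int v\,d(P_n-P)+O\big(\|T_n-\mathrm{id}\|^2_{L^2(\rho)}\big).$$

The squared norm is of order at least $n^{-2/d}$. Direct linearization is therefore suited to smooth problems with $d\le3$, and no novelty is claimed for that case. For $d\ge4$ the error bound is at least as large as the leading term.

The available limit theorems, surveyed in [6], avoid this obstacle in various ways. In [5, 23], the support of $P$ is finite. In [12] the problem is regularized by an entropy, and in [18] the data are smoothed and the densities are smooth functions on a torus. For uniform points on a torus, Gaussian fluctuations of the displacement are obtained in [13] for $d=2,3$. A central limit theorem in every dimension, with centering at the mean, is proved in [7], but it concerns the optimal cost. The cost requires only continuity of the potentials as functions of $P$, whereas the map requires their derivative. That derivative has been studied for regular densities [14, 17] and for finite supports [15, 16]. To our knowledge, no limit theorem is available for integrals of $T_n$ when $P$ is a general distribution in arbitrary dimension.

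We start from an idea of Einmahl, Krajina and Segers [9]. They integrate a rank-based estimator of a concave function against a fixed weight. Derivatives are then needed only almost everywhere, concavity provides them, and a Lipschitz bound permits dominated convergence. We use the same three steps. The concavity is not apparent in our problem: we prove that when $P$ is reweighted linearly in a parameter $t$, the dual potential at each point is a semiconcave function of $t$, uniformly over discrete approximations of $P$. This follows from Prékopa's theorem and a maximum estimate for the Laplacian of a power diagram. The probabilistic step is the Efron–Stein linearization of [7].

Section 2 collects facts on transport quantiles. The statistics are defined in Section 3, and the results are stated in Section 4. Section 5 computes the limit for the matching problem. Section 6 treats a singular distribution and shows that centering at the mean cannot be avoided. The proofs are in Section 7.

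## 2. Transport quantiles

Throughout, $\log\rho$ is concave and Lipschitz on $\mathcal X$. The uniform densities on a cube and on a ball are examples. We also write $\rho$ for the corresponding measure, $Qv=\int v\,dQ$ for integrals, and $|D|$ for Lebesgue measure. Fix an open ball $B$ such that the closed concentric ball $2B$ of twice the radius lies in $\mathcal X$. We normalize $\varphi_Q$ to vanish at the center of $B$ and put

$$\psi_Q(y):=\sup_{x\in\mathcal X}\{x\cdot y-\varphi_Q(x)\},\qquad y\in\mathbb R^d.$$

Let $K\subset\mathcal X$ be compact, $x\in K$ and $0\ne y\in\partial\varphi_Q(x)$. By monotonicity, $|T_Q(x')|\ge|y|/2$ whenever $x'-x$ makes an angle of at most $\pi/3$ with $y$. These $x'$ have $\rho$-measure greater than $2\kappa$, for some $\kappa=\kappa(K)>0$. Hence

$$R_K(Q):=1+2\inf\{r\ge0:Q(|y|>r)\le\kappa\}\tag{2.1}$$

bounds the subgradients of $\varphi_{Q'}$ on $K$, for every distribution $Q'\le2Q$.

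If $Q_k\to Q$ weakly, then (2.1), the Arzelà–Ascoli theorem and uniqueness in (1.1) yield

$$\varphi_{Q_k}\to\varphi_Q\ \text{ and }\ \psi_{Q_k}\to\psi_Q\ \text{ locally uniformly},\qquad T_{Q_k}\to T_Q\ \text{ a.e.}\tag{2.2}$$

For the conjugates, note that they are uniformly Lipschitz. By concavity, their defining suprema change little, uniformly in $k$, when $\mathcal X$ is shrunk slightly toward the center of $B$.

Next, fix distinct points $y_1,\dots,y_m$. A vector $\psi\in\mathbb R^m$ determines the cells

$$V_i(\psi):=\{x\in\mathcal X:x\cdot y_i-\psi_i\ge x\cdot y_j-\psi_j\text{ for all }j\},$$

their masses $G_i(\psi):=\rho(V_i(\psi))$ and the faces $F_{ij}:=V_i\cap V_j$. We use the following results from [15, 16]. On the open set where all masses are positive, $\psi\mapsto\int_{V_i(\psi)}a$ is continuously differentiable for every $a\in C(\overline{\mathcal X})$, and

$$\frac{\partial}{\partial\psi_j}\int_{V_i(\psi)}a=\frac1{|y_i-y_j|}\int_{F_{ij}}a\,d\mathcal H^{d-1},\qquad j\ne i.\tag{2.3}$$

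Moreover, $G$ is a $C^1$ diffeomorphism from this set, modulo constant vectors, onto the open probability simplex. Its derivative is $-\Lambda$, where

$$(\Lambda v)_i:=\sum_{j\ne i}c_{ij}(v_i-v_j),\qquad c_{ij}:=\frac1{|y_i-y_j|}\int_{F_{ij}}\rho\,d\mathcal H^{d-1}.\tag{2.4}$$

The graph with edges $\{c_{ij}>0\}$ is connected. If $Q=\sum_ip_i\delta_{y_i}$ with all $p_i>0$, then $\psi_i=\psi_Q(y_i)$ solves $G(\psi)=p$, and $T_Q=y_i$ almost everywhere on $V_i$.

## 3. Estimation and testing

Let $\mathcal G$ be the set of bounded measurable functions $g$ with compact support in $\mathcal X$ and $\int g\rho=0$. For $g\in\mathcal G$, and for continuous vector fields $\xi$ with compact support in $\mathcal X$, define the moments

$$\theta_g(Q):=\int g\,\varphi_Q\,\rho,\qquad L_\xi(Q):=\int\xi\cdot T_Q\,\rho.$$

For smooth $\xi$ we have $L_\xi=\theta_g$ with $g=-\rho^{-1}\operatorname{div}(\rho\xi)$. Given independent observations $Y_1,\dots,Y_n$ from $P$, the estimators are $\theta_g(P_n)$ and $L_\xi(P_n)$.

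For finitely supported $Q$, let $I_Q=I_Q^g$ be the function on its support that solves

$$\Lambda I_Q=b,\qquad QI_Q=0,\qquad\text{where }b_i:=\int_{V_i}g\rho.\tag{3.1}$$

The derivative of $\theta_g$ with respect to $\psi_i$ is $-b_i$, and $\Lambda$ is symmetric. Hence, along a differentiable path $Q_s=\sum_ip_i(s)\delta_{y_i}$ with positive weights,

$$\frac d{ds}\theta_g(Q_s)=\sum_iI_{Q_s}(y_i)\,p_i'(s).\tag{3.2}$$

For $g=(g_1,\dots,g_q)^\top\in\mathcal G^q$, these definitions apply componentwise. We estimate the asymptotic covariance matrix by

$$\hat\Sigma_n:=\frac1n\sum_{i=1}^nI_{P_n}(Y_i)I_{P_n}(Y_i)^\top.$$

Suppose that a second, independent sample of size $n$ from $P^*$ has empirical measure $P_n^*$. To test $P=P^*$, we use

$$S_n:=\frac n2\{\theta_g(P_n)-\theta_g(P_n^*)\}^\top\hat\Sigma_n^{-1}\{\theta_g(P_n)-\theta_g(P_n^*)\}.$$

Under the null hypothesis the two biases cancel exactly.

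## 4. Results

The first result holds for every distribution. For $g\in\mathcal G$ and small $|t|$, let $Q^t$ be the image of $(1+tg)\rho$ under $T_Q$.

**Theorem 4.1 (Differentiability).** *Let $P$ be any distribution on $\mathbb R^d$ and let $g\in\mathcal G$. There is a bounded function $I_P=I_P^g$ with $PI_P=0$ such that*

$$\frac d{dt}\theta_g\big((1+th)P\big)\Big|_{t=0}=P(hI_P)\tag{4.1}$$

*for every bounded measurable $h$ with $Ph=0$. For $y,y'$ in a set of $P$-probability one,*

$$I_P(y)-I_P(y')=\frac d{dt}\{\psi_{P^t}(y')-\psi_{P^t}(y)\}\Big|_{t=0}.\tag{4.2}$$

*Moreover, $PI_P^2=0$ if and only if $\mathbb E[g(X)\mid T_P(X)]=0$ for $X\sim\rho$.*

If $P$ is absolutely continuous, then $T_P$ is injective outside a null set, so $PI_P^2>0$ unless $g=0$ almost everywhere.

The only condition on $P$ in the central limit theorem is

(C) $\mathbb E|Y_1|^\varepsilon<\infty$ for some $\varepsilon>0$.

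It ensures that the expectations below exist for large $n$.

**Theorem 4.2 (Asymptotic normality).** *Let $d\ge1$ and assume* (C). *For every $g\in\mathcal G$,*

$$\sqrt n\{\theta_g(P_n)-\mathbb E\theta_g(P_n)\}-\frac1{\sqrt n}\sum_{i=1}^nI_P(Y_i)\to0\quad\text{in }L^2.\tag{4.3}$$

*In particular, $n\operatorname{Var}\theta_g(P_n)\to PI_P^2$ and*

$$\sqrt n\{\theta_g(P_n)-\mathbb E\theta_g(P_n)\}\xrightarrow{d}N(0,PI_P^2).$$

*The same statements hold for $L_\xi$ whenever $\xi$ is Hölder continuous with compact support in $\mathcal X$, with a bounded, centered function $I_P^\xi$ that is linear in $\xi$.*

By (4.1), the limiting variance is the nonparametric information bound for $\theta_g(P)$. It can be estimated by solving the linear system (3.1).

**Corollary 4.3 (Test).** *Assume* (C), *let $g\in\mathcal G^q$ and put $\Sigma:=P(I_PI_P^\top)$. Then $\hat\Sigma_n\to\Sigma$ in probability. If $\Sigma$ is nonsingular, then $S_n\xrightarrow{d}\chi^2_q$ when $P^*=P$, and $S_n\to\infty$ in probability when $\theta_g(P^*)\ne\theta_g(P)$.*

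For an open set $D$, let $H^{-s}(D)$ be the dual of the closure of $C_c^\infty(D;\mathbb R^d)$ in the Sobolev space $H^s(\mathbb R^d;\mathbb R^d)$.

**Theorem 4.4 (Quantile process).** *Assume* (C). *If $D$ is open, $\overline D\subset\mathcal X$ and $s>d/2$, then $\sqrt n(T_n-\mathbb ET_n)$ converges weakly in $H^{-s}(D)$ to a centered Gaussian element $Z$ with $\operatorname{Var}Z(\xi)=P\{(I_P^{\xi/\rho})^2\}$.*

The last result concerns integrals of the transport plan,

$$\pi_f(Q):=\int f(x,T_Q(x))\rho(x)\,dx.$$

For $f(x,y)=a(x)v(y)$, the statistic $\pi_f(P_n)$ is the linear rank statistic $n^{-1}\sum_i\bar a_iv(Y_i)$, where $\bar a_i$ is the $\rho$-average of the score function $a$ over the cell of $Y_i$.

**Theorem 4.5 (Transport plan).** *Let $P$ have compact support and let $T_P$ be Hölder continuous on an open set $D\subset\mathcal X$. Let $f\in C^2(\mathbb R^d\times\mathbb R^d)$ vanish for $x$ outside a compact subset of $D$. Then (4.3) holds with $\theta_g$ replaced by $\pi_f$ and $I_P$ replaced by $I_P^\xi$, where $\xi(x):=\nabla_yf(x,T_P(x))$.*

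By [1], the Hölder condition holds locally on $\mathcal X$ if $P$ has a density bounded away from zero and infinity on a convex support.

The results do not cover test functions that reach the boundary of $\mathcal X$, or reference measures that are not log-concave, such as the spherical uniform distribution or a finite grid.

## 5. Example 1: Optimal matching

Let $P=\rho$ be uniform on $\mathcal X$, so that $T_P$ is the identity. For a centered function $h$, let $Nh$ be the centered weak solution of $-\Delta u=h$ with Neumann boundary condition. We claim that $I_P^g=Ng$.

Let $h$ be bounded and centered, and let $\varphi_t$ be the potential of $(1+th)\rho$. The inequality $W_2(\mu,\nu)\le2\|\mu-\nu\|_{\dot H^{-1}(\mu)}$ of [21] gives $\|\nabla\varphi_t-\mathrm{id}\|_{L^2}=O(t)$. Taylor's formula in (1.1) then yields

$$\int\nabla v\cdot\frac{\nabla\varphi_t-\mathrm{id}}t=\int vh+O(t),\qquad v\in C^2(\mathbb R^d).$$

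Hence $(\varphi_t-|x|^2/2)/t$ converges to $Nh$, weakly in $H^1(\mathcal X)$ modulo constants. The derivative in (4.1) is thus $P(gNh)=P(hNg)$, which proves the claim.

On the unit cube, with $\hat g_k$ the coefficients of $g$ in the orthonormal cosine basis, we obtain

$$n\operatorname{Var}\theta_g(P_n)\to\sum_{k\in\mathbb N_0^d\setminus\{0\}}\frac{\hat g_k^2}{\pi^4|k|^4}.$$

The limit in Theorem 4.4 is $\nabla N$ applied to centered white noise. This is the field suggested by the linearization proposed in [2] and found on the torus, for $d=2,3$, in [13]. The latter paper also treats mesoscopic scales, which we do not. At the macroscopic scale, the prediction is correct for the centered map in every dimension.

## 6. Example 2: Uniform distribution on a sphere

Let $d\ge2$, let $\rho$ be uniform on the unit ball and let $P$ be uniform on the unit sphere. Then $\varphi_P(x)=|x|$. The map $T_P(x)=x/|x|$ is discontinuous at the origin and has a singular derivative everywhere else. Theorem 4.2 still applies. By Theorem 4.1, the limiting variance is positive unless $\int_0^1g(ry)r^{d-1}\,dr=0$ for almost every unit vector $y$.

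Take $\xi(x)=a(|x|)x$, where $a\ge0$ is smooth, nonzero and compactly supported in $(0,1)$. Since $T_n$ and $T_P$ take values on the sphere,

$$L_\xi(P)-L_\xi(P_n)=\frac12\int a(|x|)\,|x|\,|T_n-T_P|^2\rho\ \ge\ c\,n^{-2/(d-1)}$$

for some $c>0$. The inequality holds because $n$ caps whose radius is a small multiple of $n^{-1/(d-1)}$ cover at most half of the sphere. For $d\ge6$ it follows that $\sqrt n\{L_\xi(P_n)-L_\xi(P)\}\to-\infty$. The expectation in Theorem 4.2 therefore cannot in general be replaced by the population value.

## 7. Proofs

Constants $C,c>0$ may change from line to line. Unless stated otherwise, they depend only on $d$, $\mathcal X$, $\rho$ and on fixed compact sets and exponents. They never depend on the number or the masses of the atoms.

In the first two lemmas, $Q=\sum_ip_i\delta_{y_i}$, $T=T_Q$, and $R\ge1$ bounds the subgradients of $\varphi=\varphi_Q$ on $2B$. For $v\in\mathbb R^m$, let $\tilde v$ be the function on $\mathcal X$ equal to $v_i$ on $V_i$. Put

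$$\mathcal E(v):=\sum_{i<j}c_{ij}(v_i-v_j)^2,\qquad\Omega_R:=\{|T|\le R\},\qquad n_{ij}:=\frac{y_j-y_i}{|y_j-y_i|}.$$

Thus $n_{ij}$ is the unit normal to $F_{ij}$ pointing into $V_j$.

The first lemma adapts the translation estimate for finite volume schemes [10], which was applied to power diagrams in [20].

**Lemma 7.1.** *There is a constant $C_1\ge1$ such that, if $\tilde v$ vanishes on at least half of $B$, then*

$$\int_{\Omega_{C_1R}}\tilde v^2\le CR\,\mathcal E(v).\tag{7.1}$$

*Moreover, for $(D,D')=(B,B)$ and for $(D,D')=(\Omega_R,\Omega_{C_1R})$,*

$$\int_D\tilde v^2\le CR\,|D'\cap\{\tilde v\ne0\}|^{1/d}\,\mathcal E(v).\tag{7.2}$$

**Proof.** Almost every segment $[x,x+z]\subset\mathcal X$ crosses the faces transversally, one at a time. The numbers $|y_i-y_j||n_{ij}\cdot z|$ belonging to the crossed faces sum to $\{T(x+z)-T(x)\}\cdot z$. By the Cauchy–Schwarz inequality,

$$|\tilde v(x+z)-\tilde v(x)|^2\le\{T(x+z)-T(x)\}\cdot z\sum_{F_{ij}\text{ crossed}}\frac{(v_i-v_j)^2}{|y_i-y_j||n_{ij}\cdot z|}.$$

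For fixed $z$, the set of $x$ whose segment crosses $F_{ij}$ has measure at most $\mathcal H^{d-1}(F_{ij})|n_{ij}\cdot z|$. The integral of the sum over $x$ is therefore at most $C\mathcal E(v)$.

Let $R'\ge R$, $x\in\Omega_{R'}$, $x'\in B$, $0<r\le1$ and $z=r(x'-x)$. Monotonicity gives

$$\{T(x+z)-T(x)\}\cdot z\le\{T(x')-T(x)\}\cdot z\le CR'r.$$

Changing variables from $x'$ to $z$, with $dx'=r^{-d}dz$ and $|z|\le Cr$, we obtain

$$\int_{\Omega_{R'}}\int_B|\tilde v(x+r(x'-x))-\tilde v(x)|^2\,dx'\,dx\le CR'r\,\mathcal E(v).\tag{7.3}$$

Taking $r=1$ gives (7.1), for any fixed $C_1$.

We next show that $x+z\in\Omega_{C_1R}$ if $x\in\Omega_R$, for a suitable $C_1$. Let $\delta$ be the radius of $B$ and $e$ a unit vector. Since $x'+\delta e\in2B$, convexity yields

$$\varphi(x+z+r\delta e)\le\varphi(x)+r\{\varphi(x'+\delta e)-\varphi(x)\}\le\varphi(x)+CRr.$$

Also $\varphi(x+z)\ge\varphi(x)-CRr$. Thus $r\delta\,e\cdot T(x+z)\le CRr$, as required.

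In both cases, then, $x\in D$ implies $x+z\in D'$. Let $M:=|D'\cap\{\tilde v\ne0\}|$, which we may assume positive, and choose $r=\min\{1,(2M/|B|)^{1/d}\}$. For each $x\in D$, we have $\tilde v(x+r(x'-x))=0$ for at least half of the $x'\in B$. Now (7.3) gives (7.2). $\square$

The next lemma uses Stampacchia's truncation method [24].

**Lemma 7.2.** *Let $\bar\Lambda$ be defined as in (2.4) from symmetric weights $\bar c_{ij}\ge c_{ij}/2$. Suppose that zero is a median of $\tilde v$ on $B$, with respect to Lebesgue measure.*

(i) *If $\sum_i|(\bar\Lambda v)_i|\le1$, then $|\Omega_R\cap\{|\tilde v|>\lambda\}|\le C(R/\lambda)^{1+1/d}$ for all $\lambda>0$. In particular, $\int_{\Omega_R}|\tilde v|\le CR$.*

(ii) *If $(\bar\Lambda v)_i\le\nu_i:=p_i\mathbf 1\{|y_i|\le R\}$ for all $i$, then $\max_iv_i\le CR$.*

**Proof.** If $\beta$ is nondecreasing and 1-Lipschitz, then

$$\mathcal E(\beta(v))\le2\sum_{i<j}\bar c_{ij}\{\beta(v_i)-\beta(v_j)\}(v_i-v_j)=2\,\beta(v)\cdot\bar\Lambda v.\tag{7.4}$$

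(i) By (7.4), both $\min(v_+,\lambda)$ and $\min\{(v-\lambda)_+,\lambda\}$ have energy at most $2\lambda$. Applying (7.1) to the first gives $|\Omega_{C_1R}\cap\{\tilde v>\lambda\}|\le CR/\lambda$. Applying (7.2) to the second then gives

$$\lambda^2|\Omega_R\cap\{\tilde v>2\lambda\}|\le CR(R/\lambda)^{1/d}\lambda.$$

The same argument applies to $-v$.

(ii) Put $\nu_i^0:=(\sum_j\nu_j)|V_i\cap B|/|B|$ and solve $\bar\Lambda v'=\nu-\nu^0$ with $\min_iv_i'=0$. For two indices $k,l$, solve $\bar\Lambda\gamma=e_k-e_l$ with $\tilde\gamma$ of median zero on $B$. Since $B\subset\Omega_R$, part (i) gives

$$v_k'-v_l'=\gamma\cdot(\nu-\nu^0)\le C\int_{\Omega_R}|\tilde\gamma|\le CR.$$

It therefore suffices to bound $w:=v-v'$ from above. We have $\bar\Lambda w\le\nu^0$, and $\tilde w\le0$ on at least half of $B$.

For $\lambda\ge0$, let $A(\lambda):=\int_B(\tilde w-\lambda)_+$ and $M(\lambda):=|B\cap\{\tilde w>\lambda\}|$, so that $A'=-M$ almost everywhere. By (7.4),

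$$\mathcal E((w-\lambda)_+)\le CA(\lambda).$$

The Cauchy–Schwarz inequality and (7.2) now give $A^2\le CRM^{1+1/d}A$. Consequently $(A/R)^{1/(d+1)}$ is at most $C$ at zero and has derivative at most $-c/R$ while it is positive. So $A(\lambda)=0$ for some $\lambda\le CR$. For this $\lambda$, the vector $(w-\lambda)_+$ has zero energy and vanishes on the cells meeting $B$ in positive measure. Since the graph is connected, $w\le\lambda$. $\square$

Fix $g\in\mathcal G$, without loss of generality with $|g|\le1$. Let $K\subset\mathcal X$ be a compact convex set containing $2B$ and the support of $g$. If $R\ge1$ bounds the subgradients of $\varphi_Q$ on $K$, then $|b_i|\le p_i\mathbf 1\{|y_i|\le R\}$ in (3.1). Applying Lemma 7.2(ii) to $\pm I_Q$, recentered at a median, gives

$$\max I_Q-\min I_Q\le CR.\tag{7.5}$$

For $\ell\in\mathbb N$, let $\chi_\ell(y):=\min\{1,(\ell+1-|y|)_+\}$. For any distribution $Q$ with $Q\chi_\ell>0$, define

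$$\Psi_Q^\ell(t,y):=\psi_{Q^t}(y)-\frac{Q(\chi_\ell\psi_{Q^t})}{Q\chi_\ell},\qquad|t|<\tfrac12.$$

The following lemma is the main step. A related use of the Brunn–Minkowski inequality appears in [15], where it shows that the vectors $\psi$ with positive cell masses form a convex set.

**Lemma 7.3.** *Let $Q$ be finitely supported with $Q\chi_\ell>0$, and put $R:=\max\{R_K(Q),\ell+1\}$. For every atom $y$ of $Q$, the function $t\mapsto\Psi_Q^\ell(t,y)$ is continuously differentiable, with derivative bounded by $CR$, and*

$$t\mapsto\Psi_Q^\ell(t,y)-\frac{CR}{Q\chi_\ell}\,t^2\quad\text{is concave}.$$

*Its derivative at zero is $-I_Q(y)$ plus a constant not depending on $y$.*

**Proof.** The weights of $Q^t$ are $p(t)=p+tb$, and $p/2\le p(t)\le2p$. By (2.1), Lemma 7.2 applies to every $Q^t$ with the same $R$. The vector $\psi(t):=(\Psi_Q^\ell(t,y_i))_i$ satisfies

$$G(\psi(t))=p(t),\qquad\sum_ip_i\chi_\ell(y_i)\psi_i(t)=0.\tag{7.6}$$

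It is therefore continuously differentiable and $\Lambda_t\psi'(t)=-b$, where $\Lambda_t$ is the Laplacian of $Q^t$. This identifies $\psi'(0)$. Lemma 7.2(ii) bounds the oscillation of $\psi'(t)$ by $CR$, and (7.6) then bounds its entries.

Fix $t$, and put $u:=\psi'(t)$ and $h_i:=b_i/p_i(t)$. The set

$$\{(\tau,x):x\in V_i(\psi(t)+\tau u)\}$$

is convex, and $\rho$ is log-concave. By Prékopa's theorem [22], which states that marginals of log-concave functions are log-concave, the function $\tau\mapsto G_i(\psi(t)+\tau u)$ is log-concave. Its logarithmic derivative at zero is $h_i$, and $|h_i|\le2\cdot\mathbf 1\{|y_i|\le R\}$. Hence, for small $|\tau|$,

$$G_i(\psi(t)+\tau u)\le p_i(t)e^{\tau h_i}\le G_i(\psi(t+\tau))+4\tau^2p_i(t)\mathbf 1\{|y_i|\le R\}.\tag{7.7}$$

Let $v:=\psi(t+\tau)-\psi(t)-\tau u$. Then

$$G(\psi(t)+\tau u)-G(\psi(t+\tau))=\bar\Lambda v,$$

where $\bar\Lambda$ is the average of the Laplacians along the segment between the two arguments. By continuity, its weights are at least half of those of $\Lambda_t$ when $|\tau|$ is small enough. How small may depend on $Q$ and $t$.

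The entries of $\bar\Lambda v$ sum to zero, so (7.7) also gives $\sum_i|(\bar\Lambda v)_i|\le8\tau^2$. Let $\mu$ be a median on $B$ of $\tilde v$, formed with the cells of $Q^t$. The two parts of Lemma 7.2 give

$$\sum_ip_i\chi_\ell(y_i)|v_i-\mu|\le CR\tau^2,\qquad\max_iv_i\le\mu+CR\tau^2.$$

By (7.6), $\sum_ip_i\chi_\ell(y_i)v_i=0$, and so $|\mu|\le CR\tau^2/Q\chi_\ell$. Thus $v_i\le A\tau^2$ for all $i$, with $A=CR/Q\chi_\ell$.

We have shown that $\psi_i(t)-At^2$ lies locally below its tangent at every point. Such a function is concave. Indeed, otherwise its difference with some chord would have a negative minimum, and the tangent inequality would fail at the leftmost minimizer. $\square$

**Lemma 7.4.** *For every distribution $P$, there are a bounded function $I_P$ with $PI_P=0$ and a set $\mathcal Y$ with $P(\mathcal Y)=1$ such that (4.2) holds on $\mathcal Y$. If finitely supported distributions $Q_k$ converge weakly to $P$, and atoms $y_k,y_k'$ of $Q_k$ converge to $y,y'\in\mathcal Y$, then*

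$$I_{Q_k}(y_k)-I_{Q_k}(y_k')\to I_P(y)-I_P(y').\tag{7.8}$$

**Proof.** Fix $\ell$ with $P\chi_\ell>0$. For any $y\in\mathbb R^d$, there are finitely supported $Q_k\to P$ with atoms $y_k\to y$. For every such sequence, (2.2) gives $Q_k^t\to P^t$, and then

$$\Psi_{Q_k}^\ell(t,y_k)\to\Psi_P^\ell(t,y),\qquad|t|<\tfrac12.\tag{7.9}$$

By tightness, $R_K(Q_k)$ is bounded, and its upper limit has a bound depending only on $P$. By Lemma 7.3, the functions $\Psi_P^\ell(\cdot,y)$ are therefore Lipschitz and semiconcave, uniformly in $y$.

In particular, their right and left derivatives at zero exist and satisfy $\partial^+(y)\le\partial^-(y)$. By definition, $\int\chi_\ell\Psi_P^\ell(t,\cdot)\,dP=0$ for all $t$. Dominated convergence gives

$$\int\chi_\ell\,\partial^+\,dP=\int\chi_\ell\,\partial^-\,dP=0.$$

Hence $\partial^+=\partial^-$ for $P$-almost every $y$ with $|y|\le\ell$.

Let $\mathcal Y$ be the set of $y$ for which this equality holds for all integers $\ell\ge|y|$ with $P\chi_\ell>0$. Then $P(\mathcal Y)=1$, and the derivative in (4.2) exists for $y,y'\in\mathcal Y$. Fixing $y'$ defines $I_P$ up to a constant.

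If concave functions converge pointwise on an open interval, then their derivatives converge at every point where the limit is differentiable. Applying this to (7.9), after subtracting a common multiple of $t^2$, proves (7.8). By (7.5), $I_P$ is bounded, and we choose the constant so that $PI_P=0$. $\square$

**Proof of Theorem 4.1.** Formula (4.2) is part of Lemma 7.4. Choose measurable maps $r_k:\mathbb R^d\to\mathbb R^d$ with finite range and $r_k(y)\to y$ for all $y$. Let $Q_{k,s}$ be the image of $(1+sh)P$ under $r_k$. For small $|t|$, (3.2) and $Ph=0$ give

$$\theta_g(Q_{k,t})-\theta_g(Q_{k,0})=\int_0^t\!\iint\{I_{Q_{k,s}}(r_k(y))-I_{Q_{k,s}}(r_k(y'))\}h(y)\,P(dy)P(dy')\,ds.$$

By (7.5), (7.8) and dominated convergence, the double integral tends to $P(hI_P)$ as $k\to\infty$ and $s\to0$ jointly. Let $k\to\infty$, using (2.2) on the left-hand side. Dividing by $t$ and letting $t\to0$ proves (4.1).

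If $\mathbb E[g(X)\mid T_P(X)]=0$, then $P^t=P$, and $I_P=0$ by (4.2). Conversely, suppose that $PI_P^2=0$. Let $v$ be smooth and supported in $\{|y|\le\ell\}$, and regard it as a vector by restriction to the atoms of $Q_k:=Q_{k,0}$.

We first bound $\mathcal E(v)$. The $a$th coordinate of $T_{Q_k}$, truncated at $\pm(\ell+1)$, is monotone on lines parallel to the $a$th axis. Across a face with $\min(|y_i|,|y_j|)\le\ell$, it jumps by at least $|(n_{ij})_a|\min(|y_i-y_j|,1)$. Integrating over these lines and summing over $a$ shows that the sum of $\mathcal H^{d-1}(F_{ij})\min(|y_i-y_j|,1)$ over such faces is at most $C(\ell+1)$. Hence $\mathcal E(v)\le C_v$, uniformly in $k$.

By (3.1) and the Cauchy–Schwarz inequality,

$$\Big(\int v(T_{Q_k})g\rho\Big)^2=(v\cdot\Lambda I_{Q_k})^2\le\mathcal E(v)\;b\cdot I_{Q_k}\le C_v\,Q_k|I_{Q_k}|.$$

The right-hand side tends to zero by (7.5) and (7.8). So $\int v(T_P)g\rho=0$ for all $v\in C_c^\infty(\mathbb R^d)$, which is the assertion. $\square$

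To handle Hölder fields and transport plans, we need one more estimate.

**Lemma 7.5.** *Let $K_0,K_1,K$ be compact subsets of $\mathcal X$, each contained in the interior of the next, with $2B\subset K$. Let $Q$ be finitely supported and let $R\ge1$ bound the subgradients of $\varphi_Q$ on $K$. If $\Lambda\gamma=e_k-e_l$, then*

$$\sum_{i<j}|\gamma_i-\gamma_j|\,\mathcal H^{d-1}(F_{ij}\cap K_1)\le CR\log(2/\min_ip_i).\tag{7.10}$$

*If $0<\alpha<1$ and $\xi$ is smooth with support in $K_0$, then, for $g=-\rho^{-1}\operatorname{div}(\rho\xi)$,*

$$\max I_Q^g-\min I_Q^g\le CR\,\|\xi\|_{C^\alpha}.\tag{7.11}$$

**Proof.** Let $0\le\eta\le1$ be smooth, equal to one on $K_1$ and supported in $K$. For $z\in[0,1]^m$, put

$$S(z):=\sum_{i<j}(z_i^2+z_j^2)|y_i-y_j|\int_{F_{ij}}\eta^2\,d\mathcal H^{d-1}.$$

The divergence theorem, applied in each cell, gives

$$\sum_{i<j}(z_j^2y_j-z_i^2y_i)\cdot n_{ij}\int_{F_{ij}}\eta^2\,d\mathcal H^{d-1}=-\int\tilde z^2\,T_Q\cdot\nabla\eta^2.$$

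Further,

$$2(z_j^2y_j-z_i^2y_i)\cdot n_{ij}=(z_i^2+z_j^2)|y_i-y_j|+(z_j^2-z_i^2)(y_i+y_j)\cdot n_{ij}.$$

By the Cauchy–Schwarz inequality, $S(z)\le CR\int_K\tilde z^2+CR\{\mathcal E(z)S(z)\}^{1/2}$. Therefore

$$S(z)\le CR\int_K\tilde z^2+CR^2\mathcal E(z).\tag{7.12}$$

Normalize $\tilde\gamma$ to have median zero on $B$. Let $\beta_a$ be truncation at $\pm2^aR$, and write $\gamma=\sum_{a\ge0}\gamma^a$, where $\gamma^0:=\beta_0(\gamma)$ and $\gamma^a:=\beta_a(\gamma)-\beta_{a-1}(\gamma)$ for $a\ge1$. By (7.4) and Lemma 7.2(i),

$$\mathcal E(\gamma^a)\le CR2^a,\qquad\int_K|\tilde\gamma^a|\le CR2^{-a/d}.\tag{7.13}$$

For $a\ge1$, take $z=\min(|\gamma|/\lambda,1)$ with $\lambda=2^{a-1}R$. The same two results give $\mathcal E(z)\le C/\lambda$ and $\int_K\tilde z^2\le CR/\lambda$. So $S(z)\le CR2^{-a}$ by (7.12). For $a=0$, this bound holds with $z\equiv1$. In both cases, $\gamma_i^a\ne\gamma_j^a$ implies $z_i^2+z_j^2\ge1$. Hence

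$$\sum_{i<j}|\gamma_i^a-\gamma_j^a|\,\mathcal H^{d-1}(F_{ij}\cap K_1)\le C\{\mathcal E(\gamma^a)S(z)\}^{1/2}\le CR.\tag{7.14}$$

A cell $V_i$ that meets $K$ lies in $\Omega_R$, up to a null set, so Lemma 7.2(i) gives $|\gamma_i|\le CR/p_i$. Thus only $C\log(2/\min_ip_i)$ of the $\gamma^a$ are nonzero on such cells. Summing (7.14) proves (7.10).

For (7.11), put $\sigma=\rho\xi$. Then

$$I_Q^g(y_k)-I_Q^g(y_l)=\gamma\cdot b=-\sum_{a\ge0}\int\tilde\gamma^a\operatorname{div}\sigma.$$

In the $a$th term, let $\sigma_r$ be a mollification of $\sigma$ at scale $r=c2^{-a/(2d)}$, with $c$ so small that $\sigma_r$ is supported in $K_1$. Use integration by parts and (7.14) for $\sigma-\sigma_r$, and (7.13) for $\sigma_r$. The term is then bounded by

$$CR\|\xi\|_{C^\alpha}(r^\alpha+2^{-a/d}r^{-1}),$$

which is summable over $a$. $\square$

**Proof of Theorem 4.2.** Let $Y_0$ be a further independent observation from $P$. Let $P_n'$ be $P_n$ with $Y_1$ replaced by $Y_0$, and put $Q_{n,s}:=(1-s)P_n+sP_n'$. By (3.2) for $0<s<1$, and by (2.2) at the endpoints,

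$$n\{\theta_g(P_n')-\theta_g(P_n)\}=\int_0^1\{I_{Q_{n,s}}(Y_0)-I_{Q_{n,s}}(Y_1)\}\,ds.\tag{7.15}$$

We show that the right-hand side converges in $L^2$ to $I_P(Y_0)-I_P(Y_1)$.

(i) *Almost sure convergence of the integrand.* With probability one, $Y_0,Y_1\in\mathcal Y$ and $Q_{n,s}\to P$ weakly for every $s$. Lemma 7.4 then gives convergence for every $s\in(0,1)$.

(ii) *Uniform integrability.* Let $\bar P_n$ be the empirical measure of $Y_0,\dots,Y_n$ and put $R_n:=R_K(\bar P_n)$. Since $Q_{n,s}\le2\bar P_n$, the integrand is bounded by $CR_n$, by (7.5). Also $|\theta_g(P_n)|\le CR_n$. The event $R_n>1+2r$ requires more than $\kappa(n+1)$ observations to exceed $r$ in norm. By (C) and Markov's inequality,

$$\mathbb P(R_n>1+2r)\le2^{n+1}\mathbb P(|Y_1|>r)^{\kappa(n+1)}\le(C_Pr^{-\varepsilon\kappa})^{n+1}.$$

Hence $\limsup_n\mathbb ER_n^4<\infty$, and the convergence in $L^2$ follows.

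Now $U_n:=\theta_g(P_n)-P_nI_P$ is a symmetric function of the sample. Let $U_n'$ be its value after replacing $Y_1$ by $Y_0$. We have proved that $n(U_n'-U_n)\to0$ in $L^2$. The Efron–Stein inequality gives

$$n\operatorname{Var}U_n\le\frac{n^2}2\,\mathbb E(U_n'-U_n)^2\to0,$$

which is (4.3). The limit law follows from the classical central limit theorem.

This covers $L_\xi$ for smooth $\xi$. For such fields supported in a fixed compact set, and with $K$ enlarged as in Lemma 7.5, (7.8), (7.11) and (7.15) yield

$$\|I_P^\xi\|_{L^\infty(P)}\le C_P\|\xi\|_{C^\alpha},\qquad|L_\xi(P_n')-L_\xi(P_n)|\le CR_n\|\xi\|_{C^\alpha}/n.\tag{7.16}$$

A Hölder field is the limit of its mollifications in $C^\alpha$ for small $\alpha$. The first bound therefore extends $I_P^\xi$ linearly to Hölder fields, and both bounds persist. By the second bound and the Efron–Stein inequality, $\limsup_nn\operatorname{Var}L_\xi(P_n)\le C_P\|\xi\|^2_{C^\alpha}$. Applying this to the difference between $\xi$ and its mollifications extends (4.3). $\square$

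**Proof of Corollary 4.3.** Consider one component of $g$, and put $D_n:=I_{P_n}-I_P$. By exchangeability,

$$\mathbb E\,P_n(D_n-P_nD_n)^2\le\tfrac12\mathbb E\{D_n(Y_1)-D_n(Y_2)\}^2.$$

This tends to zero by Lemma 7.4 and the moment bound for $R_n$. Since $P_nD_n=-P_nI_P\to0$, we get $P_nD_n^2\to0$ in probability. The law of large numbers then gives $\hat\Sigma_n\to\Sigma$. The null distribution follows from (4.3), applied to both samples, and Slutsky's lemma. The last assertion follows from (2.2). $\square$

**Proof of Theorem 4.4.** Choose $s'\in(d/2,s)$. The space $H^{s'}$ embeds in $C^\alpha$ for some $\alpha>0$, and $\int\xi\cdot T_Q=L_{\xi/\rho}(Q)$. By (7.16),

$$\|T_{P_n'}-T_{P_n}\|_{H^{-s'}(D)}\le CR_n/n.$$

Summing the Efron–Stein inequality over an orthonormal basis gives

$$\limsup_n\,n\,\mathbb E\|T_n-\mathbb ET_n\|^2_{H^{-s'}(D)}<\infty.$$

The embedding of $H^{-s'}(D)$ in $H^{-s}(D)$ is compact, so the sequence is tight in the latter space. Theorem 4.2 identifies the limit law of every continuous linear functional. $\square$

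**Proof of Theorem 4.5.** Here constants may also depend on $P$ and $f$. The field $\xi$ is Hölder continuous with compact support. Put $f_0(x,y):=f(x,y)-\xi(x)\cdot y$, so that $\pi_f=L_\xi+\pi_{f_0}$. By Theorem 4.2, it suffices to show that $n\operatorname{Var}\pi_{f_0}(P_n)\to0$.

Let $K_0\subset D$ be a compact set outside which $f(\cdot,y)$ vanishes for all $y$. For $Q$ concentrated on the support of $P$, define

$$\epsilon(Q):=\sup\{|y-T_P(x)|:x\in K_0,\ y\in\partial\varphi_Q(x)\}.$$

If $Q$ is finitely supported and $x\in F_{ij}\cap K_0$, then

$$|f_0(x,y_i)-f_0(x,y_j)|\le C\epsilon(Q)|y_i-y_j|.$$

Suppose that $Y_0\ne Y_1$, since otherwise $P_n'=P_n$. Along the path $Q_{n,s}$, the derivative of the vector $\psi$ is $-\gamma/n$, where $\Lambda\gamma=e_k-e_l$ and $k,l$ are the indices of $Y_0,Y_1$. All weights are at least $s(1-s)/n$. By (2.3) and (7.10),

$$\Big|\frac d{ds}\pi_{f_0}(Q_{n,s})\Big|=\frac1n\Big|\sum_{i<j}\frac{\gamma_i-\gamma_j}{|y_i-y_j|}\int_{F_{ij}}\{f_0(x,y_i)-f_0(x,y_j)\}\rho\,d\mathcal H^{d-1}\Big|\le\frac{C\epsilon(Q_{n,s})}n\log\frac{2n}{s(1-s)}.$$

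It remains to bound $\epsilon(Q)$. Let $\alpha$ be the Hölder exponent of $T_P$, and suppose that $|y-T_P(x)|=\epsilon>0$ for some $x\in K_0$ and $y\in\partial\varphi_Q(x)$. Consider the points $x'$ with $|x'-x|\le c\epsilon^{1/\alpha}$ for which $x'-x$ makes an angle of at most $\pi/3$ with $y-T_P(x)$. Monotonicity and Hölder continuity give $|T_Q(x')-T_P(x')|\ge\epsilon/4$ at these points. Hence

$$\epsilon(Q)^{2+d/\alpha}\le C\|T_Q-T_P\|^2_{L^2(\rho)}.$$

By [8], $\|T_Q-T_P\|_{L^2(\rho)}\le CW_1(Q,P)^{1/6}$ for targets in a fixed compact set and a source density bounded away from zero and infinity on a compact convex set. Moreover, $W_1(Q_{n,s},P_n)\le C/n$, and partitioning the support of $P$ into small cubes shows that $\mathbb EW_1(P_n,P)\le Cn^{-c}$. Thus $\mathbb E\sup_s\epsilon(Q_{n,s})^2\le Cn^{-c}$. Integrating the derivative bound over $s$ and applying the Efron–Stein inequality gives

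$$n\operatorname{Var}\pi_{f_0}(P_n)\le Cn^{-c}\log^2(2n)\to0.\qquad\square$$
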